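\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathcal{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\title{On another problem of Johnson and Wolfe}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B04. Secondary 46B20, 46B28, 52A21.}

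\begin{abstract}
In 1963, Lindenstrauss \cite{L} proved that finite-dimensional polyhedral spaces have property~B: norm-attaining operators into them are dense, whatever the domain.
Whether all finite-dimensional spaces have this property is a question going back to Johnson and Wolfe \cite{JW}.
Their problem on complex $C(K)$-spaces was recently solved in \cite{GMR}, while this one is listed as open, even for the Euclidean plane, in \cite{M2,KLMW,KLMR}.
The classical sufficient conditions \cite{L,AAP} are of a polyhedral nature, and the counterexamples in \cite{G,A,M1} have infinite-dimensional range.
We determine which finite-dimensional spaces with a piecewise analytic norm, and in particular with a semialgebraic norm, have property~B.
They are exactly those whose unit sphere has, at every regular point, at most one non-zero principal curvature in the real case, and at most two in the complex case.
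In the real case, the condition is sufficient for an arbitrary norm as soon as it holds almost everywhere.
Sufficiency rests on a second-order Bishop--Phelps theorem, which we prove by means of the heat semigroup.
Necessity rests on the fact that the Laplacian does not control the Hessian in the supremum norm.
\end{abstract}

\maketitle

\section{Auxiliary lemmas}

We write $B_X$ and $S_X$ for the closed unit ball and the unit sphere of a Banach space $X$ over $\K=\R$ or $\CC$, and $NA(X,Y)$ for the set of norm-attaining operators in $L(X,Y)$.
The space $Y$ has \emph{property~B} if $NA(X,Y)$ is dense in $L(X,Y)$ for every Banach space $X$ over the same field.
Euclidean norms are denoted by $|\cdot|$.

If $Y$ is finite-dimensional, we put $\nu(y)=\|y\|$ and denote by $D^2\nu(y)$ the Hessian of $\nu$ on the underlying real space.
For $y\in S_Y$, its rank is the number of non-zero principal curvatures of $S_Y$ at $y$.
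We shall use Alexandrov's theorem: a convex function on $\R^n$ has a second-order Taylor expansion at almost every point (see \cite[Theorem~A.2]{CIL}).
In this sense $D^2\nu$ always exists almost everywhere.

Our first goal is Lemma~\ref{secondorder}, the second-order Bishop--Phelps theorem.
Fix $d\geq1$ and let $P_\rho=e^{\rho\Delta}$, $\rho\geq0$, be the heat semigroup on $\R^d$.
A map $w$ from $\R^d$ into a Banach space will be called \emph{$K$-regular} if it is the sum of a polynomial of degree at most two and a bounded continuous map, and
$$
\|D^3P_\rho w\|_\infty\leq K\rho^{-1/2}\qquad\text{for every }\rho>0.
$$
There is a constant $c_d\geq1$, depending only on $d$, with the following two properties.
First, every bounded continuous map $F$ satisfies
\begin{equation}\label{smoothing}
\|\Delta P_\rho F\|_\infty+\rho^{1/2}\|D^3P_\rho F\|_\infty\leq c_d\|F\|_\infty/\rho.
\end{equation}
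Second, every $K$-regular map $w$ is of class $C^1$ and, with $\kappa=c_dK$,
\begin{equation}\label{regular}
\begin{aligned}
\|\nabla\Delta P_\rho w\|_\infty&\leq\kappa\rho^{-1/2},
&\qquad \|\Delta P_\rho w-\Delta P_{\rho'}w\|_\infty&\leq\kappa\,|\log(\rho/\rho')|,\\
\|\nabla P_\rho w-\nabla w\|_\infty&\leq\kappa\rho^{1/2},
&\|P_\rho w-w-\rho\Delta P_\rho w\|_\infty&\leq\kappa\rho.
\end{aligned}
\end{equation}
Indeed, \eqref{smoothing} follows by differentiating the Gaussian kernel.
In the same way, writing $P_\rho=P_{\rho/2}P_{\rho/2}$, we get $\|\Delta^2P_\rho w\|_\infty=O(K/\rho)$.
Since $\partial_\rho P_\rho=\Delta P_\rho$, the estimates \eqref{regular} then follow by integration in $\rho$.

Given $0<m<1$, we fix the following constants until the end of the proof of Lemma~\ref{secondorder}.
Put $a=(1-m)/4$ and $M=m+3a<1$, choose $\Lambda\geq2$ such that
\begin{equation}\label{Lambda}
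\frac{\Lambda M+1}{\Lambda-1}+\frac{21d}{\Lambda}\leq1,
\end{equation}
and set
$$
\kappa=\min\Big\{\frac1{\Lambda^2},\frac{a}{4\Lambda}\Big\},\qquad K=\frac{\kappa}{c_d},\qquad \lambda=\frac{K}{16c_d}.
$$
For a real-valued function $w$ and $\rho>0$, define
$$
\Psi_\rho(w)=\Delta P_\rho w-M-\frac{P_\rho w}{\Lambda\rho}.
$$
We call $w:\R^d\to\R$ \emph{admissible} if it is non-negative and $K$-regular, and $\Psi_\rho(w)\leq0$ for every $\rho>0$.

\begin{lemma}\label{gradient}
Every admissible function $w$ satisfies $|\nabla w|^2\leq2w$.
\end{lemma}

\begin{proof}
It is enough to check this at the origin.
If $w(0)=0$, then $\nabla w(0)=0$.
Otherwise, put $r=\sqrt{2w(0)}$, $\rho=\Lambda r^2$, $Q=D^2P_\rho w(0)$ and $\ell=\tr Q$.
Taylor's formula for $P_\rho w$, together with \eqref{regular}, gives
\begin{equation}\label{taylor}
0\leq w(t)\leq\frac{r^2}{2}+\langle\nabla w(0),t\rangle+\frac12\langle Qt,t\rangle+5\kappa\rho\qquad\text{for }|t|\leq\sqrt\rho.
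\end{equation}
Adding these inequalities for $t$ and $-t$, with $|t|=\sqrt\rho$, we see that every eigenvalue of $Q$ is at least $-1/\Lambda-10\kappa\geq-11/\Lambda$.

On the other hand, $P_\rho w(0)\leq w(0)+\rho\ell+\kappa\rho\leq\rho(\ell+1)$.
Thus $\Psi_\rho(w)(0)\leq0$ yields $\ell\leq M+(\ell+1)/\Lambda$, that is, $\ell\leq(\Lambda M+1)/(\Lambda-1)$.
By \eqref{Lambda}, every eigenvalue of $Q$ is therefore at most $1-10/\Lambda$.
Applying \eqref{taylor} to a vector $t$ of length $r$ opposite to $\nabla w(0)$, we obtain
$$
r|\nabla w(0)|\leq\frac{r^2}2+\Big(1-\frac{10}\Lambda\Big)\frac{r^2}2+\frac{5r^2}{\Lambda}=r^2.
$$
This proves the lemma.
\end{proof}

\begin{lemma}\label{jump}
Let $w$ be admissible, let $\delta>0$, and let $\varphi\leq M-a$ be a bounded continuous function such that $\widetilde w=P_\delta w-\delta\varphi\geq0$.
Then, for every $\rho>0$,
$$
\Psi_\rho(\widetilde w)\leq\delta\Big(|\Delta P_\rho\varphi|-\frac{a}{2\Lambda\max\{\rho,\delta\}}\Big).
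$$
\end{lemma}

\begin{proof}
All functions are evaluated at a fixed point.
Put $q(s)=P_sw$, $\ell(s)=q'(s)=\Delta P_sw$ and $u=\delta/\rho$.
It suffices to prove that
$$
B:=\ell(\rho+\delta)-M-\frac{P_\rho\widetilde w}{\Lambda\rho}\leq-\frac a2\min\Big\{\frac u\Lambda,1\Big\}.
$$
Observe that $P_\rho\widetilde w\geq0$ and $P_\rho\widetilde w\geq q(\rho+\delta)-\delta(M-a)$.

\medskip\noindent
\textbf{Case 1.} Suppose that $u\leq\Lambda$, and put $b=\Psi_\rho(w)\leq0$.
By \eqref{regular}, $|\ell(s)-\ell(\rho)|\leq\kappa u$ for $\rho\leq s\leq\rho+\delta$.
Hence $q(\rho+\delta)\geq q(\rho)+\delta(\ell(\rho)-\kappa u)$.
Since $\ell(\rho)-M\geq b$, we get
$$
B\leq b+\kappa u-\frac u\Lambda\big(\ell(\rho)-\kappa u-M+a\big)
\leq\Big(1-\frac u\Lambda\Big)b+2\kappa u-\frac{au}{\Lambda}\leq-\frac{au}{2\Lambda}.
$$

\medskip\noindent
\textbf{Case 2.} Suppose that $u\geq\Lambda$, and write $\ell=\ell(\rho+\delta)$.
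If $\ell\leq M-a/2$, then $B\leq-a/2$.
Otherwise, both $\ell-\kappa$ and $\ell-\kappa-M+a$ are positive.
Since $w\geq0$, \eqref{regular} gives $q(\rho+\delta)\geq(\rho+\delta)(\ell-\kappa)\geq\delta(\ell-\kappa)$.
Therefore,
$$
B\leq\ell-M-\frac u\Lambda(\ell-\kappa-M+a)\leq\kappa-a\leq-\frac a2,
$$
as required.
\end{proof}

Let now $X$ be a real Banach space and let $C\subset B_X$ be non-empty, closed and convex.
Denote by $E$ the space of continuous affine functions on $X$, with the supremum norm over $B_X$.
Suppose that $H_0:\R^d\to E$ is a polynomial of degree two and that, for some $a_0>0$,
\begin{equation}\label{H0}
\Delta H_0=-m\qquad\text{and}\qquad H_0(t)(y)\leq-a_0|t|^2\quad(t\in\R^d,\ y\in C).
\end{equation}
For $0\leq\delta\leq1$, let $\ZZ_\delta$ be the set of all maps $H=H_0+U$, with $U:\R^d\to E$ bounded and continuous, such that
\begin{enumerate}[(Z1)]
\item $U$ is $K$-regular;
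\item $t\mapsto-H(t)(y)$ is admissible for every $y\in C$;
\item $\|P_1U\|_\infty\leq e^{8d(1-\delta)}$.
\end{enumerate}
These sets contain $H_0$, and they increase as $\delta$ decreases.
By Taylor's formula,
\begin{equation}\label{landau}
\|\nabla P_1U\|_\infty\leq\|P_1U\|_\infty+K\qquad\text{and}\qquad\|\Delta P_1U\|_\infty\leq d\,(4\|P_1U\|_\infty+K).
\end{equation}
Together with \eqref{regular}, this gives a constant $C_d$, depending only on $d$, such that
\begin{equation}\label{Ubound}
\|U\|_\infty\leq C_d\qquad\text{and}\qquad\|\nabla U\|_\infty\leq C_d\qquad\text{whenever }H_0+U\in\ZZ_0.
\end{equation}

Consider on $\ZZ_0$ the topology of pointwise convergence of the numbers $H(t)(y)$, for $t\in\R^d$ and $y\in X$.
By \eqref{Ubound}, along a convergent net the functions $U(\cdot)(y)$ converge boundedly and locally uniformly, so (Z1)--(Z3) pass to the limit.
By the theorems of Banach--Alaoglu and Tychonoff, the set
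$$
\mathcal K=\{(\delta,H):0\leq\delta\leq1,\ H\in\ZZ_\delta\}
$$
is compact.
The function $(\delta,H,t,y)\mapsto P_\delta H(t)(y)$ is continuous on $\mathcal K\times\R^d\times C$, where $C$ carries the norm topology, and
\begin{equation}\label{coercive}
P_\delta H(t)(y)\leq\min\{0,\ C_d-a_0|t|^2\}.
\end{equation}
For $y\in C$ and $0<\delta\leq1$, define
$$
\Phi(y,\delta)=\min\Big\{-\frac{P_\delta H(t)(y)}{\delta}:H\in\ZZ_\delta,\ t\in\R^d\Big\}\geq0.
$$
The next lemma is the heart of the argument.
It allows us to pass to an arbitrarily small value of $\delta$, and the distance by which the point has to move is paid for by a decrease of $\Phi$.

\begin{lemma}\label{descent}
Let $x\in C$ and $0<\delta_0\leq1$, and suppose that $\Phi(x,\delta_0)<c\leq m+a$.
Then, for every $0<\eta\leq1$, there exist $y\in C$ and $0<\delta\leq\eta$ such that
$$
\Phi(y,\delta)+\lambda\|y-x\|<c.
$$
\end{lemma}

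\begin{proof}
Assume the contrary, that is,
\begin{equation}\label{contrary}
P_\delta H(t)(y)+c\delta\leq\lambda\delta\|y-x\|\qquad(0<\delta\leq\eta,\ H\in\ZZ_\delta,\ t\in\R^d,\ y\in C).
\end{equation}
Choose $c'$ and $c''$ with $\Phi(x,\delta_0)<c''<c'<c$.
Let $(\delta,H,s)$ be a point of $\mathcal K\times\R^d$ at which
\begin{equation}\label{tomax}
P_\delta H(s)(x)+c''\delta
\end{equation}
is maximal.
The maximum is positive, so $\delta>0$.
We shall construct a competitor with a larger value.

\medskip\noindent
\textbf{Step 1: the competitor.}
Choose $N\geq2$ with $(1-2^{1-N})c'>c''$.
Put $\theta_i=2^{-i}$ for $1\leq i<N$, and $\theta_N=2^{1-N}$.
Then $\sum_i\theta_i=1$ and $\theta_i\leq2\theta_{i+1}$.
The function $\psi(\rho)=P_\rho H(s)(x)$ is smooth for $\rho>0$.
Hence there is $0<\delta_1\leq\min\{\eta,\delta\}$ such that
\begin{equation}\label{delta1}
\frac{\psi(\delta+\rho)-\psi(\delta)}{\rho}-\psi'(\delta)+(1-\theta_N)c'-c''>0\qquad\text{for }0<\rho\leq\delta_1.
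\end{equation}

Suppose that $\delta_i\leq\delta_1$ has been chosen and $i<N$.
Since $H\in\ZZ_\delta\subset\ZZ_{\delta_i}$, \eqref{contrary} and the Hahn--Banach theorem give, for every $t\in\R^d$, a functional $k_t\in B_{X^*}$ such that
$$
P_{\delta_i}H(t)(y)+c\delta_i\leq\lambda\delta_ik_t(y-x)\qquad(y\in C).
$$
If $c$ is replaced by $c'$, the same functional works on a neighbourhood of $t$.
By \eqref{coercive}, the zero functional works for large $|t|$.
A finite smooth partition of unity therefore produces a smooth, compactly supported map $k_i:\R^d\to B_{X^*}$ such that, if $F_i:\R^d\to E$ is defined by
$$
F_i(t)(y)=c'-\lambda k_i(t)(y-x),
$$
then the values of $R_i=P_{\delta_i}H+\delta_iF_i$ are non-positive on $C$.
Note that $F_i(t)(x)=c'$ and $\|F_i-c'\|_\infty\leq2\lambda$.
In particular, $F_i(t)\leq m+2a=M-a$ on $C$.

Now choose $0<\delta_{i+1}\leq\delta_i$ so small that $\|\Delta F_i\|_\infty+\|D^3F_i\|_\infty\leq\lambda/\delta_{i+1}$.
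Using this for $\rho\leq\delta_{i+1}$, and \eqref{smoothing} for $\rho\geq\delta_{i+1}$, we get
\begin{equation}\label{force}
\|\Delta P_\rho F_i\|_\infty+\rho^{1/2}\|D^3P_\rho F_i\|_\infty\leq\frac{2c_d\lambda}{\max\{\rho,\delta_{i+1}\}}\qquad(\rho>0).
\end{equation}
When $\delta_N$ is reached, put $F_N=0$ and $R_N=P_{\delta_N}H$.
For $0\leq\tau\leq\delta_N$, define
$$
H^\tau=H+\tau\sum_{i=1}^N\frac{\theta_i}{\delta_i}(R_i-H).
$$
This is a convex combination of $H,R_1,\dots,R_N$, so its values are non-positive on $C$.

\medskip\noindent
\textbf{Step 2: $H^\tau$ belongs to $\ZZ_{\delta-\tau}$.}
The point is that the loss of regularity caused by $F_i$ is repaired by the smoothing at the next scale $\delta_{i+1}$.
Fix $\rho>0$ and put
$$
\Sigma=\sum_{i=1}^N\frac{\theta_i}{\max\{\rho,\delta_i\}}.
$$
By \eqref{force}, and since $\theta_i\leq2\theta_{i+1}$ and $F_N=0$,
\begin{equation}\label{totalforce}
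\sum_{i=1}^N\theta_i\big(\|\Delta P_\rho F_i\|_\infty+\rho^{1/2}\|D^3P_\rho F_i\|_\infty\big)\leq4c_d\lambda\Sigma=\frac K4\Sigma.
\end{equation}
As $(1+u)^{-1/2}\leq1-\frac14\min\{u,1\}$ for $u\geq0$, we have
$$
\rho^{1/2}\|D^3P_\rho R_i\|_\infty\leq K-\frac{K\delta_i}{4\max\{\rho,\delta_i\}}+\delta_i\rho^{1/2}\|D^3P_\rho F_i\|_\infty.
$$
Taking the convex combination and using \eqref{totalforce}, we obtain $\rho^{1/2}\|D^3P_\rho H^\tau\|_\infty\leq K$.
This is (Z1).

Next, let $y\in C$ and apply Lemma~\ref{jump} to $w=-H(\cdot)(y)$, $\delta_i$ and $\varphi=F_i(\cdot)(y)$.
Since $\Psi_\rho$ is affine, \eqref{totalforce} gives
$$
\Psi_\rho\big(-H^\tau(\cdot)(y)\big)\leq\tau\Big(\frac K4-\frac a{2\Lambda}\Big)\Sigma\leq0.
$$
This is (Z2).

Finally, write $H=H_0+U$ and $\beta=e^{8d(1-\delta)}\geq1$.
We have
$$
\frac{R_i-H}{\delta_i}=\frac{P_{\delta_i}U-U}{\delta_i}-m+F_i.
$$
By \eqref{landau}, it follows that
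$$
\|P_1(H^\tau-H_0)\|_\infty\leq\beta+\tau\big(\|\Delta P_1U\|_\infty+2\big)\leq\beta(1+8d\tau)\leq e^{8d(1-\delta+\tau)}.
$$
This is (Z3).

\medskip\noindent
\textbf{Step 3: the contradiction.}
The value of \eqref{tomax} at $(\delta-\tau,H^\tau,s)$ is
$$
\psi(\delta-\tau)+\tau\sum_{i=1}^N\theta_i\,\frac{\psi(\delta-\tau+\delta_i)-\psi(\delta-\tau)}{\delta_i}+\tau(1-\theta_N)c'+c''(\delta-\tau).
$$
By \eqref{delta1}, its derivative at $\tau=0$ is positive.
This contradicts the choice of $(\delta,H,s)$.
\end{proof}

We can now prove the second-order version of the Bishop--Phelps theorem \cite{BP}.
The iteration in its proof is modelled on that of Ekeland's principle \cite{E}.
For $d=1$, the link between inequalities of this type and norm-attaining operators of rank two was pointed out by Kadets, L\'opez, Mart\'in and Werner \cite{KLMW}.

\begin{lemma}\label{secondorder}
Let $C\subset B_X$ be a non-empty closed convex set in a real Banach space $X$, and let $f:X\to\R$ and $G:X\to\R^d$ be continuous and affine.
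Let $S_0$ and $S_1$ be positive definite $d\times d$ matrices with
$$
\tr(S_0^{-1}S_1)<1.
$$
Suppose that $\sup_Cf=0$ and that $f+\frac12\langle S_0G,G\rangle\leq0$ on $C$.
Then there exist continuous affine maps $f'$ and $G'$, arbitrarily close to $f$ and $G$ uniformly on $B_X$, and a point $x\in C$, such that
$$
f'(x)=0,\qquad G'(x)=0\qquad\text{and}\qquad f'+\tfrac12\langle S_1G',G'\rangle\leq0\ \text{ on }C.
$$
\end{lemma}

\begin{proof}
After a linear change of coordinates, we may assume that $S_1=I$.
Choose $a_0>0$ such that the matrix $A=S_0^{-1}+2a_0I$ has trace $m<1$.
Given $r>0$, define
$$
H_0(t)=r^{-2}f+r^{-1}\langle t,G\rangle-\tfrac12\langle At,t\rangle.
$$
The hypothesis implies \eqref{H0}, so the preceding construction applies.

Since $H_0\in\ZZ_1$, we have $\Phi(y,1)\leq m-r^{-2}f(y)$ for $y\in C$.
Hence there is $x_0\in C$ with $\Phi(x_0,\delta_0)<m+a/2$, where $\delta_0=1$.
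Applying Lemma~\ref{descent} repeatedly, we find $x_j\in C$ and $0<\delta_j\leq2^{-j}$ such that
$$
\Phi(x_{j+1},\delta_{j+1})+\lambda\|x_{j+1}-x_j\|<\Phi(x_j,\delta_j)+2^{-j-2}a<m+a
$$
for every $j\geq0$.
As $\Phi\geq0$, the series $\sum_j\|x_{j+1}-x_j\|$ converges.
Let $x\in C$ be the limit of $(x_j)$.

Choose $H_j\in\ZZ_{\delta_j}$ and $s_j\in\R^d$, for $j\geq1$, with $P_{\delta_j}H_j(s_j)(x_j)\geq-\delta_j$.
The sequence $(s_j)$ is bounded by \eqref{coercive}.
Passing to a cluster point, we obtain $H=H_0+U\in\ZZ_0$ and $s\in\R^d$ such that $H(s)(x)=0$.
In particular, $a_0|s|^2\leq C_d$.
Define
\begin{align*}
f'&=r^2H(s)=f+r\langle s,G\rangle+r^2\big(U(s)-\tfrac12\langle As,s\rangle\big),\\
G'&=r\nabla H(s)=G+r\big(\nabla U(s)-As\big).
\end{align*}
By \eqref{Ubound}, these maps are as close as we wish to $f$ and $G$ when $r$ is small.
Lemma~\ref{gradient}, applied to $-H(\cdot)(y)$, gives $|G'(y)|^2\leq-2f'(y)$ for every $y\in C$.
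Since $f'(x)=0$, we also have $G'(x)=0$.
\end{proof}

The next lemma puts the image of an operator in general position.
Its proof adapts that of Jensen's lemma \cite[Lemma~A.3]{CIL}.
From now on, $Y$ is finite-dimensional and carries an auxiliary inner product, whose real part is denoted by $\langle\cdot,\cdot\rangle$.

\begin{lemma}\label{position}
Let $B\neq\{0\}$ be a compact absolutely convex subset of $Y$, let $\Omega\subset Y$ have null complement, and let $\varepsilon>0$.
Then there exist $V\in L(Y,Y)$, $p\in Y^*$, $u_0\in\Omega\cap V(B)$ and $c>0$ such that $\|V-I\|<\varepsilon$, $\|p\|<\varepsilon$ and
\begin{equation}\label{decay}
\|z\|+\re p(z)\leq\|u_0\|+\re p(u_0)-c|z-u_0|^2\qquad\text{for every }z\in V(B).
\end{equation}
\end{lemma}

\begin{proof}
For a large number $n$, and with Euclidean distances, put
$$
\phi(u)=\|u\|-\frac n2\dist(u,B)^2\qquad\text{and}\qquad\Gamma(\xi)=\max_{u\in Y}\big(\phi(u)+\langle\xi,u\rangle\big).
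$$
Both $\Gamma$ and $\phi+\frac n2|\cdot|^2$ are convex.
Hence, if $u$ is a maximizer for $\xi$, then
$$
\phi(u+v)\geq\phi(u)-\langle\xi,v\rangle-\frac n2|v|^2\qquad(v\in Y).
$$
If, in addition, $u'$ is a maximizer for $\xi'$, then
$$
\phi(u+v)\leq\phi(u')-\langle\xi',u+v-u'\rangle\leq\phi(u)+\langle\xi'-\xi,u'-u\rangle-\langle\xi',v\rangle.
$$
Taking $v=(\xi'-\xi)/n$, we get $|\xi'-\xi|\leq2n|u'-u|$.
So the set of those $\xi$ which have a maximizer outside $\Omega$ is a Lipschitz image of a null set, and it is null.
By Alexandrov's theorem, there is an arbitrarily small $\xi$ which has a maximizer $u_0\in\Omega$ and at which $\Gamma$ has a second-order expansion.
Then, for some $L>0$ and all small $\xi''$,
$$
\phi(u)+\langle\xi,u\rangle\leq\Gamma(\xi+\xi'')-\langle\xi'',u\rangle\leq\Gamma(\xi)-\langle\xi'',u-u_0\rangle+L|\xi''|^2.
$$
Taking for $\xi''$ a small multiple of $u-u_0$, we see that $\phi(u)+\langle\xi,u\rangle\leq\Gamma(\xi)-c|u-u_0|^2$ on any given bounded set, for some $c>0$.

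Write $u_0=z_0+y$, where $z_0$ is the point of $B$ nearest to $u_0$.
Comparing the values at $u_0$ and $z_0$, we get $|y|=O(1/n)$.
Let $p\in Y^*$ have real part $\langle\xi,\cdot\rangle$.
The inequality in \eqref{decay} then holds whenever $\dist(z,B)\leq|y|$.

In particular, $z_0$ is the only maximizer on $B$ of the convex function $z\mapsto\|z+y\|+\re p(z)$, so it is an extreme point of $B$.
Choose $z^*\in Y^*$ with $z^*(z_0)=1$, $|z^*|\leq1$ on $B$, and $z^*=0$ on the orthogonal complement of $B$.
Its norm is bounded by a constant depending only on $B$.
The operator $Vz=z+z^*(z)y$ has the required properties if $n$ is large.
\end{proof}

The following is a variant of Stegall's rank-one perturbation argument \cite{S}.

\begin{lemma}\label{rankone}
Let $X\neq\{0\}$ and $Y$ be real, and let $T\in L(X,Y)$, $y\in Y$ and $g\in X^*$.
If $x\mapsto\|Tx+y\|+g(x)$ attains its supremum on $B_X$, then there is $T'\in NA(X,Y)$ with $\|T'-T\|\leq2\|y\|+\|g\|$.
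\end{lemma}

\begin{proof}
By convexity, the supremum $\mu$ is attained at some $x_0\in S_X$.
Choose $x^*\in S_{X^*}$ with $x^*(x_0)=1$, and $e\in S_Y$ with $Tx_0+y=\|Tx_0+y\|e$.
Put $g_1=g+\|y\|x^*$ and
$$
T'x=Tx+x^*(x)y+g_1(x)e.
$$
If $x\in B_X$ and $g_1(x)\geq0$, then
$$
\|T'x\|\leq\|Tx+y\|+(1-x^*(x))\|y\|+g_1(x)\leq\mu+\|y\|.
$$
By symmetry, $\|T'\|\leq\mu+\|y\|$.
Since $T'x_0=(\mu+\|y\|)e$, the operator $T'$ attains its norm.
\end{proof}

The last lemma provides the counterexamples.
It uses Lindenstrauss' observation that every point of $B_{c_0}$ can be moved in all its late coordinates, which is also the basis of \cite{M1}.
We combine it with the classical logarithmic cut-off of a harmonic polynomial.
Holomorphic functions were used earlier, in a different way, in Lomonosov's counterexample to the complex Bishop--Phelps theorem \cite{Lo}.

\begin{lemma}\label{counterexample}
Suppose that $\nu$ is of class $C^2$ near a point $e_0\in S_Y$ and that $\rank D^2\nu(e_0)>\dim_\R\K$.
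Then there is a separable Banach space $X$ over $\K$ such that $NA(X,Y)$ is not dense in $L(X,Y)$.
\end{lemma}

\begin{proof}
Let $y^*\in S_{Y^*}$ be the supporting functional at $e_0$, and let $S=D^2\nu(e_0)$.
This form is positive semidefinite and has $e_0$ in its kernel.
By hypothesis, its restriction to $\ker y^*$ has rank at least two.
Choose $e_1,e_2\in\ker y^*$ with $S(e_i,e_j)=\delta_{ij}$.

For $t,u\in\K^2$, write $t\cdot u=t_1u_1+t_2u_2$ and $u\cdot e=u_1e_1+u_2e_2$.
Put $\alpha=9/10$ and
$$
h(t)=\frac{\alpha|\re t|^2+\beta|\im t|^2}{2},\qquad h^*(u)=\frac{|\re u|^2}{2\alpha}+\frac{|\im u|^2}{2\beta},
$$
where $0<\beta<\alpha$ is so small that $\frac12S(u\cdot e,u\cdot e)<h^*(u)$ for $u\neq0$.
For real $r$ and $(r,u)\to(1,0)$, we have
$$
\|re_0+u\cdot e\|=r+\tfrac12S(u\cdot e,u\cdot e)+o(|u|^2).
$$
Hence we can fix $0<b\leq\beta$ such that
\begin{equation}\label{peak}
\|re_0+u\cdot e\|<1\quad\text{if}\quad 0\leq r\leq1-h^*(u),\quad|u|\leq b\quad\text{and}\quad(r,u)\neq(1,0).
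\end{equation}

\medskip\noindent
\textbf{Step 1: the space.}
Identify $\R^2$ with $\CC$.
Let $C_0^2$ be the space of complex-valued $C^2$ functions on $\CC$ which vanish at infinity together with their first and second derivatives.
For $Q\in C_0^2$, put
$$
\mathcal DQ=(Q,\ \partial Q,\ \bar\partial Q,\ \partial\bar\partial Q,\ \bar\partial^2Q)\in C_0(\CC,\ell_\infty^5).
$$
Only the derivative $\partial^2Q$ is missing from this list.
Given $\eta>0$, let $X$ be the space of all $x=(r,u,Q,\sigma)$ such that $r\in\K$, $u\in\K^2$, $Q\in C_0^2$, $\sigma=(\sigma_n)_{n\geq1}$ is a null sequence in $C_0(\CC,\ell_\infty^5)$, and
$$
\mathcal DQ=\eta\sum_{n=1}^\infty2^{-n}\sigma_n.
$$
For $t\in\K^2$, put
$$
g_x(t)=r+t\cdot u+Q(\re t),
$$
where the last term is replaced by its real part if $\K=\R$.
With the norm
\begin{equation}\label{norm}
\|x\|=\max\Big\{\sup_{|t|\leq1}\frac{|g_x(t)|}{1+h(t)},\ \ \frac{|u|}b,\ \ 2\|\partial^2Q\|_\infty,\ \ \sup_n\|\sigma_n\|_\infty\Big\},
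\end{equation}
$X$ is a separable Banach space over $\K$.
Define $Tx=re_0+u\cdot e$.
Evaluating at $(1,0,0,0)$, we see that $\|T\|\geq1$.

We claim that, if $\eta$ is small, no operator $T'$ with $\|T'-T\|\leq\eta$ attains its norm.
Suppose that $T'$ does.
In the rest of the proof, $o(1)$ denotes quantities which tend to $0$ with $\eta$, uniformly in all other choices.

\medskip\noindent
\textbf{Step 2: norming pairs.}
Let $x=(r,u,Q,\sigma)\in B_X$ satisfy $\|T'x\|=\|T'\|$, and assume first that $r\geq0$.
Then $\|Tx\|\geq1-2\eta$.
Testing \eqref{norm} with $\re t=\re u/\alpha$ and $\im t=-\im u/\beta$, we get $r+h^*(u)\leq1+\eta$.
By \eqref{peak} and compactness, $r=1+o(1)$ and $u=o(1)$.
Hence $T'x=e_0+o(1)$.
As $T'(1,0,0,0)=e_0+o(1)$ too, a small increase of $r$ increases $\|T'x\|$.
Thus the first term in \eqref{norm} equals $1$.

Call $(x,t_0)$ a \emph{norming pair} if $x\in B_X$, $|t_0|\leq1$, $\|T'x\|=\|T'\|$ and $g_x(t_0)=1+h(t_0)$.
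Multiplying by a scalar of modulus one, we see that norming pairs exist.
Each of them satisfies $|r|=1+o(1)$ and $u=o(1)$.
Since $g_x(t_0)=r+o(1)$, it also satisfies $r=1+o(1)$ and $t_0=o(1)$.

Fix a norming pair, and put $z_0=\re t_0$ and
$$
R_Q(z)=\re\big(Q(z_0+z)-Q(z_0)-DQ(z_0)z\big).
$$
The last two terms in \eqref{norm} give
\begin{equation}\label{remainder}
|R_Q(z)|\leq\Big(\frac14+2\eta\Big)|z|^2\qquad(z\in\CC).
\end{equation}
The function $1+h-\re g_x$ has minimum $0$ at the interior point $t_0$ of the unit ball.
Writing $z=\re(t-t_0)$, we therefore have
$$
\re g_x(t)-1-h(t)=R_Q(z)-h(t-t_0).
$$

Consider a perturbation
$$
x'=x+(-t_0\cdot v-\mu,\ v,\ q,\ \sigma')\in X,
$$
where $v\in\R^2$, $|v|\leq\eta$, $0\leq\mu\leq\eta$, $q(z_0)=0$, $Dq(z_0)=0$ and $\sup_n\|\sigma_n+\sigma'_n\|_\infty\leq1$.
The function $g_{x'}$ is real at $t_0$ and has Lipschitz constant $o(1)$, and $\re g_{x'}\geq1/2$ on the unit ball.
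So
$$
|g_{x'}(t)|\leq\re g_{x'}(t)+(\im g_{x'}(t))^2\leq\re g_{x'}(t)+o(1)|t-t_0|^2.
$$
It follows that, for $|t|\leq1$,
\begin{equation}\label{perturbed}
|g_{x'}(t)|-1-h(t)\leq R_{Q+q}(z)-\frac{\alpha-o(1)}2|z|^2+\langle z,v\rangle-\mu.
\end{equation}

\medskip\noindent
\textbf{Step 3: every norming pair satisfies $|\partial^2Q(z_0)|<1/8$.}
Suppose that $c_0=|\partial^2Q(z_0)|\geq1/8$, and recall that $c_0\leq1/2$.
In suitable orthonormal coordinates $(z_1,z_2)$ on $\R^2$, we have
$$
R_Q(z)\leq\frac{c_0}2(z_2^2-z_1^2)+2\eta|z|^2
$$
on some neighbourhood $W$ of $0$.
Take $q=0$, $\sigma'=0$, a vector $v$ on the $z_1$-axis, and $\mu=0.99\,|v|^2/2$.
For $z\in W$, the right-hand side of \eqref{perturbed} is at most
$$
\frac{|v|^2}{2(\alpha+c_0-o(1))}-\mu\leq0,
$$
because $\alpha+c_0\geq1.025$.
For $z\notin W$, it is negative by \eqref{remainder}, provided that $v$ is small enough.
Thus the perturbations $x'_+$ and $x'_-$ which correspond to $v$ and $-v$ belong to $B_X$.

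On the other hand, $T'(-t_0\cdot v,v,0,0)=v\cdot e+o(1)|v|$.
Since $\nu$ is of class $C^2$ near $e_0$, Taylor's formula at $T'x$ gives, for small $v\neq0$,
$$
\frac{\|T'x'_+\|+\|T'x'_-\|}2-\|T'x\|=(1+o(1))\frac{|v|^2}2-(1+o(1))\mu>0.
$$
This is impossible, because $\|T'x\|=\|T'\|$.

\medskip\noindent
\textbf{Step 4: the contradiction.}
Choose $n$ with $\|\sigma_n\|_\infty\leq1/2$.
Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.
For $L>0$, define
$$
q(z_0+z)=\frac{z^2}8\,\chi\Big(\frac1L\log\frac1{|z|}\Big),\qquad q(z_0)=0.
$$
This function is smooth and supported in the disc of centre $z_0$ and radius $e^{-L}$.
It satisfies
$$
\partial^2q(z_0)=\frac14,\qquad\|\partial^2q\|_\infty\leq\frac14+O(1/L)\qquad\text{and}\qquad\|\mathcal Dq\|_\infty=O(1/L).
$$
Let $\sigma'_n=2^n\mathcal Dq/\eta$, and $\sigma'_j=0$ for $j\neq n$.
If $L$ is large, then $\|\sigma'_n\|_\infty\leq1/2$ and, by Step~3, $\|\partial^2(Q\pm q)\|_\infty\leq1/2$.
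Hence \eqref{remainder} holds for $Q\pm q$, and \eqref{perturbed} with $v=0$ and $\mu=0$ shows that both points
$$
x_\pm=x\pm(0,0,q,\sigma')
$$
belong to $B_X$.
By convexity, $\|T'x_+\|=\|T'\|$, so $(x_+,t_0)$ is a norming pair.
But
$$
|\partial^2(Q+q)(z_0)|>\frac14-\frac18=\frac18,
$$
contrary to Step~3.
\end{proof}

\section*{Main result}

A norm on a finite-dimensional space will be called \emph{piecewise analytic} if it is real analytic on an open set with null complement.
The points near which it is analytic are its \emph{regular points}.
The $\ell_p$-norms are piecewise analytic, and so is every norm with a semialgebraic unit ball (see \cite{BCR}).

\begin{theorem}\label{main}
Let $Y$ be a finite-dimensional space over $\K$ with a piecewise analytic norm $\nu$.
Then $Y$ has property~B if and only if
$$
\rank D^2\nu(y)\leq\dim_\R\K
$$
at every regular point $y$.
Moreover, the following statements hold for an arbitrary norm on $Y$.
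\begin{enumerate}[\rm(a)]
\item If $\nu$ is of class $C^2$ near some point at which $\rank D^2\nu>\dim_\R\K$, then $Y$ fails property~B, and the domain space may be chosen separable.
\item If $\K=\R$ and $\rank D^2\nu\leq1$ almost everywhere, then $Y$ has property~B.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (a) is Lemma~\ref{counterexample}, and it gives the necessity of the rank condition.
It remains to prove (b), and the sufficiency in the complex case.
Let $X$ be a Banach space and let $0\neq T\in L(X,Y)$.

\medskip\noindent
\textbf{The real case.}
Let $\Omega$ be the set of points at which $\nu$ has a second-order expansion with Hessian of rank at most one.
Given $\varepsilon>0$, apply Lemma~\ref{position} to $B=\overline{T(B_X)}$ and $\Omega$, and obtain $V$, $p$, $u_0$ and $c$.
There are $q\in Y^*$ and $b\in Y$ such that
$$
\|u_0+v\|=\|u_0\|+q(v)+\tfrac12\langle b,v\rangle^2+o(|v|^2).
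$$
Put $S_0=b\otimes b+cI$ and $S_1=b\otimes b+c_1I$, where $0<c_1<c$ is so small that
$$
\tr(S_0^{-1}S_1)=\frac{|b|^2}{|b|^2+c}+c_1\tr S_0^{-1}<1.
$$
This is where the rank condition is used.
Choose $\rho>0$ such that the error term in the expansion has modulus at most $c_1|v|^2/2$ for $|v|\leq\rho$.

Define $G(x)=VTx-u_0$, $f=(p+q)\circ G$ and
$$
\Theta=\|u_0+G\|-\|u_0\|-q\circ G+f.
$$
By convexity and \eqref{decay}, $f\leq\Theta\leq-c|G|^2$ on $B_X$.
Moreover, $\sup_{B_X}f=0$ because $u_0\in V(B)$.
On the closed convex set
$$
C=\{x\in B_X:f(x)\geq-c\rho^2/4\}
$$
we have $|G|\leq\rho/2$, and consequently $f+\frac12\langle S_0G,G\rangle\leq0$.
On $B_X\setminus C$, the function $|G|$ is bounded away from zero, so $\Theta$ has negative supremum there.

Let $f'$, $G'$ and $x_0\in C$ be given by Lemma~\ref{secondorder}, and put
$$
\Theta'=\|u_0+G'\|-\|u_0\|-q\circ G'+f'.
$$
If $f'$ and $G'$ are close enough to $f$ and $G$, then $\Theta'<0$ on $B_X\setminus C$, while on $C$ we have $|G'|\leq\rho$ and
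$$
\Theta'\leq f'+\tfrac12\langle S_1G',G'\rangle\leq0=\Theta'(x_0).
$$
So $\Theta'$ attains its supremum on $B_X$.

Write $u_0+G'(x)=T_1x+y$ with $T_1\in L(X,Y)$, and let $g$ be the linear part of $f'-q\circ G'$.
We may assume that $\|T_1-VT\|$, $\|y\|$ and $\|g-p\circ VT\|$ are smaller than $\varepsilon$.
By Lemma~\ref{rankone}, there is a norm-attaining operator at distance $O(\varepsilon)$ from $T$.
This proves (b).

\medskip\noindent
\textbf{The complex case.}
Assume that $\nu$ is piecewise analytic and that $\rank D^2\nu\leq2$ at regular points.
Let $\Omega$ be the open cone of regular points near which this rank is constant.
Its complement is null, since the zero set of a non-zero analytic function on a connected open set is null.

Apply Lemma~\ref{position} as before, and put $e=u_0/\|u_0\|\in\Omega$.
As $V(B)$ is balanced, \eqref{decay} shows that $p(u_0)\geq0$ and that $\|z\|+|p(z)|$ is maximal on $V(B)$ exactly on $\TT u_0$, where $\TT$ is the unit circle.
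We may replace $T$ by the nearby operator $x\mapsto VTx+p(VTx)e$, and normalize.
So it is enough to approximate an operator $T$ such that
\begin{equation}\label{contact}
\|T\|=1\qquad\text{and}\qquad\overline{T(B_X)}\cap S_Y=\TT e,\qquad\text{where }e\in\Omega.
\end{equation}

For $y\in\Omega$, let $J(y)\in S_{Y^*}$ be the supporting functional at $y$, and put $\gamma_0=J(e)$.
The map $J$ is analytic, its differential has the same rank as $D^2\nu$, and $J(\theta y)=\bar\theta J(y)$ for $\theta\in\TT$.
So its rank near $e$ is either one or two.
By \eqref{contact}, if $T'$ is close to $T$, then the points of maximal norm of $\overline{T'(B_X)}$ are close to $\TT e$.

If the rank is one, the constant rank theorem shows that $J(y)\in\TT\gamma_0$ near $e$.
Hence $\|T'\|=\|\gamma_0\circ T'\|$ for $T'$ close to $T$.
By the Bishop--Phelps theorem, we can choose $T'$ so that $\gamma_0\circ T'$ attains its norm, and then $T'$ attains its norm too.

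Assume now that the rank is two.
By the constant rank theorem, there is an analytic curve
$$
\gamma(t)=\gamma_0+t\gamma_1+t^2\omega(t)
$$
in $S_{Y^*}$, with $\gamma_1\notin i\R\gamma_0$, such that for every small $t_1>0$ the map $J$ sends some neighbourhood of $e$ into $\TT\gamma([-t_1,t_1])$.
Since $\re\gamma(t)(e)\leq1=\gamma_0(e)$, we have $\re\gamma_1(e)=0$.
Multiplying $\gamma(t)$ by a suitable $\exp(i\vartheta t)$, we may assume that $\gamma_1(e)=0$.
As $\gamma_1\neq0$, the functionals $\gamma_0$ and $\gamma_1$ are linearly independent over $\CC$.
Furthermore,
$$
A:=-2\re\omega(0)(e)>0.
$$
Indeed, $\re\gamma(t)(e+v)\leq\|e+v\|\leq1+\re\gamma_0(v)+L\|v\|^2$ for some $L>0$ and all small $v$.
Optimizing in $v$ gives $\re\gamma(t)(e)\leq1-\|\gamma(t)-\gamma_0\|^2/(4L)$ for small $t$.

Fix $0<\eta<1$ and put $T_\eta x=(1-\eta)Tx+\eta\gamma_0(Tx)e$.
It suffices to approximate $T_\eta$.
This operator also satisfies \eqref{contact}, and
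$$
\gamma_0\circ T_\eta=\gamma_0\circ T,\qquad\gamma_1\circ T_\eta=(1-\eta)\,\gamma_1\circ T.
$$
Choose $\sigma>0$ such that $A_0:=(1-\eta)^2(A+\sigma)<A-2\sigma$.
Put
$$
f=\re(\gamma_0\circ T)-1,\qquad G=\re(\gamma_1\circ T),\qquad C=\{x\in B_X:f(x)\geq-\delta\}.
$$
By \eqref{contact}, both $T(C)$ and $T_\eta(C)$ shrink to $e$ as $\delta\to0$.
Hence we can choose $t_0,\delta>0$ and a neighbourhood $\mathcal U$ of $T_\eta$ such that $|G|\leq At_0$ on $C$ and
\begin{equation}\label{omega}
|2\re\omega(t)(T'x)+A|\leq\sigma\qquad(x\in C,\ |t|\leq t_0,\ T'\in\mathcal U\cup\{T\}).
\end{equation}
Choosing $0<t_1\leq t_0$ small and then shrinking $\mathcal U$, we may also assume that, for $T'\in\mathcal U$,
\begin{gather}
\re\gamma(t)(T'x)\leq1-\delta/2\qquad(x\in B_X\setminus C,\ |t|\leq t_1),\label{outside}\\
\|T'\|=\sup\{\re\gamma(t)(T'x):x\in B_X,\ |t|\leq t_1\}.\label{normformula}
\end{gather}

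Since $\re\gamma(t)(Tx)\leq1$, \eqref{omega} gives $f+tG\leq(A+\sigma)t^2/2$ on $C$ for $|t|\leq t_0$.
Taking $t=G(x)/(A+\sigma)$, we obtain
$$
f+\frac{((1-\eta)G)^2}{2A_0}\leq0\qquad\text{on }C.
$$
Apply Lemma~\ref{secondorder} in the real space underlying $X$, with $d=1$, $S_0=1/A_0$ and $S_1=1/(A-2\sigma)$.
We get affine functions $f'$ and $G'$, close to $f$ and $(1-\eta)G$, and a point $x_0\in C$, such that $f'(x_0)=0$ and
$$
f'+tG'\leq(A-2\sigma)\frac{t^2}2\qquad\text{on }C,\text{ for every }t\in\R.
$$
Write $f'=f_1-\mu$ and $G'=G_1-b$, where $f_1$ and $G_1$ are real-linear, $\mu$ is close to $1$ and $b$ is close to $0$.
The functional $G_2=G_1-(b/\mu)f_1$ is equal to $G'-(b/\mu)f'$.
If the approximation is close enough, then on $C$, for $|t|\leq t_0$,
\begin{equation}\label{linearized}
f_1+tG_2-\mu=\Big(1-\frac{tb}\mu\Big)f'+tG'\leq\frac{A-2\sigma}{1-tb/\mu}\cdot\frac{t^2}2\leq(A-\sigma)\frac{t^2}2.
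\end{equation}

Every continuous real-linear functional is the real part of a complex-linear one with the same norm, and $\gamma_0,\gamma_1$ are independent over $\CC$.
So there is a complex-linear operator $T'\in\mathcal U$, as close to $T_\eta$ as we wish, with
$$
\re(\gamma_0\circ T')=f_1\qquad\text{and}\qquad\re(\gamma_1\circ T')=G_2.
$$
We may assume that $\mu\geq1-\delta/2$.
By \eqref{omega}--\eqref{linearized},
$$
\|T'\|\leq\mu=f_1(x_0)\leq\|T'x_0\|.
$$
Thus $T'$ attains its norm, and the proof is complete.
\end{proof}

For a non-zero space $Y$ with a piecewise analytic norm, let $\varrho(Y)$ be the largest rank of $D^2\nu$ at a regular point.
Then $\varrho(\R)=0$ and $\varrho(\CC)=1$.
Computing the kernels of the Hessians, one finds that
\begin{gather*}
\varrho(Y\oplus_\infty Z)=\max\{\varrho(Y),\varrho(Z)\},\qquad\varrho(Y\oplus_1Z)=\varrho(Y)+\varrho(Z),\\
\varrho(Y\oplus_pZ)=\varrho(Y)+\varrho(Z)+1\qquad(1<p<\infty).
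\end{gather*}
This makes Theorem~\ref{main} easy to apply.

\begin{corollary}\label{examples}
\leavevmode
\begin{enumerate}[\rm(i)]
\item The complex space $\ell_1^n$ has property~B if and only if $n\leq2$.
\item The real space $\ell_2^2\oplus_\infty\ell_2^2$ has property~B, and its dual $\ell_2^2\oplus_1\ell_2^2$ does not.
So property~B is preserved neither by duality in finite dimensions nor by the $\ell_1$-sum of two spaces.
It also fails to pass from a complex space to the underlying real space.
\item For $1<p<\infty$, the $\ell_p$-sum of $n$ non-zero real finite-dimensional polyhedral spaces has property~B if and only if $n\leq2$.
\item Every real two-dimensional space has property~B.
\item If $Y$ has finite dimension, at least three over $\R$ or at least two over $\CC$, and its norm is of class $C^2$ away from the origin, then $Y$ fails property~B.
\end{enumerate}
\end{corollary}

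\begin{proof}
Statements (i)--(iii) follow from the formulas for $\varrho$.
For the last assertion of (ii), note that $\ell_2^2\oplus_1\ell_2^2$ is the real space underlying the complex space $\ell_1^2$.
For (iv), observe that $y$ lies in the kernel of $D^2\nu(y)$ whenever the latter exists.
For (v), take a point of $S_Y$ with maximal Euclidean norm.
There $D^2\nu$ dominates a positive multiple of the Hessian of the Euclidean norm, so its rank is $\dim_\R Y-1>\dim_\R\K$.
\end{proof}

\begin{remark}
The trace in Lemma~\ref{secondorder} cannot be replaced by the largest eigenvalue.
Otherwise, the proof of Theorem~\ref{main}(b), with $D^2\nu(u_0)$ in place of $b\otimes b$, would apply to every real norm, contradicting Theorem~\ref{main}(a).
\end{remark}

\begin{remark}
By (a) and (b), in the real case the characterization holds for every norm which is of class $C^2$ on an open set with null complement.
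For less regular norms, a gap remains between (a) and (b), and we do not characterize property~B in that generality.
\end{remark}

\end{document}
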